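\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title[Hydrodynamics of the $\Phi^4$ field]{Hydrodynamic limit for the
conservative $\Phi^4$ dynamics in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic Cahn--Hilliard dynamics (Model B) of the renormalized
$\Phi^4_d$ field, $d=2,3$, on a large torus. For every coupling and every mass,
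including the critical point and the region of phase coexistence, the
diffusively rescaled field converges to the solution of
$\partial_tu=\Delta f'(u)$, where $f$ is the effective potential.
\end{abstract}

\maketitle

\section{Introduction}

The $\Phi^4_d$ field is a random distribution obtained as follows. Put a real
spin at each site of a lattice of mesh $\eps$, couple neighboring spins
quadratically, and confine each spin in a quartic double well. Then let
$\eps\to0$ while deepening the wells at a rate fixed by a divergent counterterm.
For $d=2,3$ the limit exists, is not Gaussian, and has a phase transition
\cite{GJS,FSS}.

Let this field evolve by the Langevin dynamics that conserves its integral.
Formally, this is the equation
\begin{equation}\label{spde}
\partial_t\phi=\Delta\big(-\Delta\phi+\lambda\phi^3+(r-\infty)\phi\big)
+\sqrt2\,\nabla\cdot\xi ,
\end{equation}
where $\xi$ is a space-time white noise. It is Model B of Hohenberg and Halperin
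\cite{HH}, the standard continuum description of a binary mixture at positive
temperature. We derive its \emph{hydrodynamic limit}. On a torus of side
$L\to\infty$ and at times of order $L^2$, the field follows the equation
$\partial_tu=\Delta f'(u)$, where $f$ is the Legendre transform of the pressure.
There is no restriction on $\lambda>0$ or $r\in\bb R$. When two phases coexist,
$f$ has a flat piece and the limit is a two-phase Stefan problem. The result
(Theorem \ref{main}) holds for the continuum dynamics, defined by its Dirichlet
form. It also holds for the lattice dynamics when $\eps\to0$ and $L\to\infty$ at
arbitrary relative speeds.

On a \emph{fixed} lattice such limits are classical. They were proved by Guo,
Papanicolaou and Varadhan \cite{GPV} for product measures, and by Rezakhanlou
\cite{R} for finite range interactions with phase transitions allowed. In the
continuum, Funaki \cite{Fu} treated convex potentials in $d=1$, where no
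renormalization is needed. For $d=2$, equation \eqref{spde} was solved on a fixed
torus by R\"ockner, Yang and Zhu \cite{RYZ}. The non-conservative dynamics is by
now well understood in large volume throughout the high temperature phase
\cite{BD,PW}. We know of no earlier hydrodynamic limit for \eqref{spde} in
$d\ge2$, at any temperature.

The lattice proofs do not survive the limit $\eps\to0$. They replace the
microscopic chemical potential, the bracket in \eqref{spde}, by a function of the
local magnetization. For $d=3$ that bracket has divergent variance even after
smearing in space. In both dimensions the one-block and two-blocks estimates rely
on a block containing a bounded number of spins. Moreover, the conservative
Dirichlet form does not control derivatives in the direction of constant fields,
so functional inequalities for the non-conservative dynamics do not apply
directly.

We use the $H_{-1}$-norm method of Chang and Yau \cite{CY}, in the form of
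\cite{GQ,J}: one compares the process with a solution of the limit equation in
$H_{-1}$, and monotonicity of $f'$ takes the place of the two-blocks estimate.
The main work is then a one-block estimate that is uniform in $\eps$. To prove it
we observe the field through a Gaussian channel of increasing precision. This is
Eldan's stochastic localization \cite{El,EM}. As in Bauerschmidt and Dagallier
\cite{BD}, the inequality of Ding, Song and Sun \cite{DSS} bounds the conditional
covariances from above. We add three ingredients. The first is a matching
\emph{lower} bound at small scales, valid under every law of bounded specific
entropy. The second is an integration by parts that conserves the integral of
the field exactly. The third is a bound on the influence of the exterior on the
pressure in a box, valid at every temperature.

Section \ref{s2} introduces the field and collects the equilibrium estimates.
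Section \ref{s3} treats the limit equation. In Section \ref{s4} we define the
dynamics, state the theorem and reduce it to two lemmas, which are proved in
Section \ref{s5}. The Appendix shows that the pressure converges uniformly in the
mesh.

\section{The $\Phi^4$ field}\label{s2}

Fix $d\in\{2,3\}$, $\lambda>0$ and $r\in\bb R$. For
$\eps\in\{\frac12,\frac14,\dots\}$ and $L\in\bb N$, let
$\Lambda=\eps\bb Z^d/L\bb Z^d$ and $N=L^d$. We write $\int$ for
$\eps^d\sum_{x\in\Lambda}$ and $|\cdot|_q$ for the corresponding $L^q$ norm.
Operators are identified with their kernels relative to $\int$. We also use the
normalized quantities
\[
\<a,a'\>=\frac1N\int aa',\qquad \|a\|^2=\<a,a\>,\qquad \bar a=\<a,1\>,\qquad
a^\circ=a-\bar a .
\]
Let $\Delta^\eps$ be the nearest-neighbor Laplacian. Let $G_\sigma$ and
$G^\infty_\sigma$ be the kernels of $(\sigma-\Delta^\eps)^{-1}$ on $\Lambda$ and
on $\eps\bb Z^d$. With
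$c_\eps=-3\lambda G_1^\infty(0)+6\lambda^2|G_1^\infty|_3^3$, the lattice
$\Phi^4_d$ measure is $\mu=\mu^{\eps,L}\propto e^{-\mc H}d\phi$, where
\[
\mc H(\phi)=\int\Big(\tfrac12\phi(-\Delta^\eps\phi)+\tfrac\lambda4\phi^4
+\tfrac12(r+c_\eps)\phi^2\Big).
\]
Constants $C$ never depend on $\eps$ or $L$.

The map $x\mapsto x/L$ sends $\Lambda$ into the unit torus $\bb T^d$. Matching
normalized Fourier modes, we regard $(\bb R^\Lambda,\<\cdot,\cdot\>)$ as a space
of trigonometric polynomials in $L^2(\bb T^d)$. The operator
$\Delta_L=L^2\Delta^\eps$ is diagonal in the Fourier basis. Its eigenvalues are
comparable to those of $\Delta$, and converge to them as $L/\eps\to\infty$. We
denote by $P_M$ the projection on frequencies of modulus at most $M$.

For $\sigma,g\in\bb R^\Lambda$, let
$\mu_{\sigma,g}=Z_\sigma(g)^{-1}\exp\{-\mc H-\frac12\int\sigma\phi^2+\int
g\phi\}\,d\phi$. Denote its mean by $b_\sigma(g)$ and its covariance operator by
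$\Sigma_\sigma(g)$, so that $\Sigma_\sigma$ is the derivative of $b_\sigma$. For
constant $\sigma$ put $S_\sigma(x)=\Sigma_\sigma(0)(0,x)$ and
$\chi_\sigma=\int S_\sigma$.

\subsection{Known results}

We use the FKG, Griffiths and GHS inequalities \cite{SG,Si}, and the following
facts.

\begin{itemize}
\item[(a)] \cite[Theorem 1.1, Corollary 1.3, Remark 1.5]{DSS} For all
$\sigma,g\in\bb R^\Lambda$ and all $k\ge0$, pointwise,
\[
0\le\Sigma_\sigma(g)\le\Sigma_\sigma(0),\qquad
b_\sigma(g+k)-b_\sigma(g-k)\le2b_\sigma(k).
\]
\item[(b)] (Tree bound \cite{BFS}.) For constant $\sigma$, the fourth cumulant of
$\mu_{\sigma,0}$ at $x_1,\dots,x_4$ is at least
$-6\lambda\int\prod_iS_\sigma(x_i-y)\,dy$.
\item[(c)] (Lee--Yang theorem \cite{SG,N}.) For constant $\kappa$,
$Z_\sigma(\kappa)/Z_\sigma(0)=e^{c\kappa^2}\prod_j(1+\kappa^2/\theta_j^2)$ with
real $c$ and $\theta_j$.
\item[(d)] (Infrared bound \cite{FSS}.) $S_\sigma\le(-\Delta^\eps)^{-1}$ as
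operators on functions of mean zero.
\item[(e)] (\cite{BFS}; on tori, \cite[Section 4]{BD}.) Consider any torus of side
at least $1$ and any mesh. Replace $r+c_\eps$ by
$1-3\lambda G_1(0)+6\lambda^2|G_1|_3^3$. There are universal $\lambda_0,c>0$ such
that $|S_0-G_1|_1+|S_0-G_1|_\infty\le c\lambda$ for $\lambda\le\lambda_0$.
\item[(f)] (\cite{GRS,P}; see also \cite{GH,HM} and \cite[Section 1]{BD}.) For
fixed $L$ and all $\lambda,r$, the susceptibility $\chi_0$ is bounded in $\eps$,
and $\mu^{\eps,L}$ converges weakly as $\eps\to0$ to the continuum measure
$\mu^{0,L}$.
\end{itemize}

\subsection{The two-point function at large mass}

\begin{proposition}\label{mass}
There is $s\ge2$ such that for $\sigma\ge s$, on any torus whose side
$L\in\eps\bb N$ satisfies $\sigma L^2\ge2$,
\begin{equation}\label{SG}
|S_\sigma-G_\sigma|_1\le C\sigma^{-3/2},\qquad
|S_\sigma-G_\sigma|_\infty\le C\sigma^{(d-3)/2}.
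\end{equation}
Moreover, $\int|x|^2S_s(x)\,dx\le C$ for $L\ge1$.
\end{proposition}

\begin{proof}
Let $c(m)=-3\lambda G_{m^2}(0)+6\lambda^2|G_{m^2}|_3^3$. For $m\ge1$ and $mL\ge1$,
standard Green function estimates give $|c(m)-c_\eps|\le Cm$ and
$|G_{m^2}|_2^2\le Cm^{d-4}$. For large $\sigma$ we can therefore solve
$m^2+c(m)=\sigma+r+c_\eps$ with $|m^2-\sigma|\le C\sqrt\sigma$. Dilating space by
$m$ and the field by $m^{1-d/2}$ turns $\mu_{\sigma,0}$ into the measure in (e)
with coupling $\lambda m^{d-4}$. Hence $|S_\sigma-G_{m^2}|_1\le Cm^{d-6}$ and
$|S_\sigma-G_{m^2}|_\infty\le Cm^{2d-6}$. The resolvent identity now gives
\eqref{SG}.

Write $S=S_\sigma$. Integration by parts under $\mu_{\sigma,0}$ and (b) give
\[
(\sigma'-\Delta^\eps)S\le\eps^{-d}1_{\{0\}}
+6\lambda^2\big(S^3*S-|S|_3^3\,S\big),
\]
where $\sigma'=\sigma+r+c_\eps+3\lambda S(0)-6\lambda^2|S|_3^3$. By \eqref{SG},
$\sigma'=\sigma+O(\sqrt\sigma)$. Integrate against
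$\theta(x)=1-\cos(2\pi x_i/L)$ to get
$\sigma'\int\theta S\le C\chi_\sigma(L^{-2}+\int\theta S^3)$. By \eqref{SG} again,
$S^3\le8G_\sigma^3+CS$. Also $\int\theta G_\sigma^3\le CL^{-2}$, because
$|x|G_\sigma(x)\le C$. For large $\sigma$ we conclude that
$\int\theta S\le CL^{-2}$. Finally, $\theta\ge8x_i^2/L^2$.
\end{proof}

We fix such an $s$, large enough that $\chi_\sigma\ge1/(2\sigma)$ for
$\sigma\ge s$. Put $\rho_\sigma=\sigma^{(d-2)/4}$. For $\tau\ge\sigma\ge s$,
\eqref{SG} implies
\begin{equation}\label{chi}
|\chi_\sigma-\sigma^{-1}|\le C\sigma^{-3/2},\qquad
\sigma|S_\sigma|_2^2\le C\rho_\sigma^2,\qquad
\exp\int_\sigma^\tau\chi_t\,dt\le C\tau/\sigma .
\end{equation}

\subsection{The pressure}

For $\kappa\in\bb R$ and $\eps\ge0$, let
$p_{\eps,L}(\kappa)=N^{-1}\log\E_\mu e^{\kappa\int\phi}$. Relative entropy is
denoted by $H(\cdot|\cdot)$.

\begin{proposition}\label{press}
For $\eps>0$ the following hold.
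\begin{itemize}
\item[i)] $Z_s(0)Z_{-s}(0)\le e^{CN}Z_0(0)^2$.
\item[ii)] For $k\in\bb R^\Lambda$, both $\log\E_\mu e^{\int k\phi}$ and
$H(\mu_{0,k}|\mu)$ are at most $CN(1+\|k\|^2)$. For every probability measure
$\nu$, $H(\nu|\mu_{s,0})\le2H(\nu|\mu)+CN$.
\item[iii)] For each $m\ge1$ there is $\kappa\in[0,Cm^3]$ with
$p_{\eps,L}'(\kappa)=m$.
\end{itemize}
Moreover, $p_{\eps,L}$ converges locally uniformly to a function $p$ as
$\eps\to0$ and $L\to\infty$ in any manner, the value $\eps=0$ being allowed.
\end{proposition}

\begin{proof}
Item i) and the convergence are proved in the Appendix. Item i) says that
$d\mu/d\mu_{s,0}$ has norm at most $e^{CN}$ in $L^2(\mu_{s,0})$. By (a),
$\log\E_{\mu_{s,0}}e^{2\int k\phi}\le2\chi_sN\|k\|^2$. The first bound in ii)
follows by the Cauchy--Schwarz inequality. The second follows from
$H(\mu_{0,k}|\mu)\le\log\E_\mu e^{2\int k\phi}$, and the third from the entropy
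inequality applied to $\log(d\mu/d\mu_{s,0})$.

Let $\kappa,\sigma\ge0$. Take the logarithmic derivative in (c), and use
$(1+x)^{-1}\ge1-x$, (b) and Griffiths' inequality. This gives
\[
p_{\eps,L}'(\kappa)\ge b_\sigma(\kappa)\ge
\chi_\sigma\kappa-\lambda\chi_\sigma^4\kappa^3 .
\]
Choose $\sigma\in[s,Cm^2]$ with $8\lambda\chi_\sigma m^2\le1$. At
$\kappa=2m/\chi_\sigma\le Cm^3$ the right side is at least $m$. Since
$p'_{\eps,L}(0)=0$, iii) follows.
\end{proof}

\section{The nonlinear heat equation}\label{s3}

The function $p$ is even and convex. By the GHS inequality $p'$ is concave on
$(0,\infty)$, and by Proposition \ref{press} it is unbounded. So $p'$ is
continuous and strictly increasing there. Consequently the \emph{effective
potential}
\[
f(u)=\sup_\kappa\{\kappa u-p(\kappa)\}
\]
is finite, convex and $C^1$. By Proposition \ref{press}, $f(u)\ge u^2/C-C$. The
derivative $f'$ vanishes exactly on $[-m^*,m^*]$, where $m^*=p'(0+)$ is the
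spontaneous magnetization. We consider
\begin{equation}\label{pde}
\partial_tU=\Delta f'(U)\quad\text{on }\bb T^d,\qquad U_0=u_0 ,
\end{equation}
and write $\|a\|_{-1}^2=\<a^\circ,(-\Delta)^{-1}a^\circ\>$.

\begin{proposition}\label{wp}
For bounded $u_0$ and $T>0$, equation \eqref{pde} has a unique solution
$U\in L^\infty(0,T;L^2)$ such that $f'(U_t)\in H^1$ for a.e.\ $t$ and
$\int_0^T\|\nabla f'(U_t)\|^2dt<\infty$. The mean $\bar U_t$ is constant. For two
solutions with the same mean, $\|U_t-U'_t\|_{-1}$ is non-increasing.
\end{proposition}

\begin{proof}
Let $\mc F(u)=\int_{\bb T^d}f(u)$ for $u\in L^2$, and $\mc F=\infty$ otherwise.
This functional is convex and lower semicontinuous on
$\{u\in H^{-1}:\bar u=\bar u_0\}$. By \cite[Chapter III]{Br} it has a gradient
flow $U$ starting from $u_0$, with $\partial_tU\in L^2(0,T;H^{-1})$ and
$\mc F(U_t)\le\mc F(u_0)$. Thus for a.e.\ $t$ the function
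$k=\Delta^{-1}\partial_tU\in H^1$ satisfies
$\mc F(U_t+a)\ge\mc F(U_t)+\<k,a\>$ for all $a\in L^2$ of mean zero. Taking $a$
bounded and supported in $\{|U_t|\le R\}$, for each $R$, shows that $f'(U_t)-k$ is
constant. So $U$ is a solution. For two solutions with the same mean,
\begin{equation}\label{mono}
\tfrac d{dt}\|U_t-U_t'\|_{-1}^2=-2\<U_t-U_t',f'(U_t)-f'(U_t')\>\le0 ,
\end{equation}
which also gives uniqueness.
\end{proof}

For $u_0\in L^2$, the solution of \eqref{pde} is defined by continuity in
$\|\cdot\|_{-1}$, from bounded data with the same mean.

\section{Hydrodynamic limit for the conservative dynamics}\label{s4}

\subsection{The conservative dynamics}

A \emph{cylinder function} is a smooth function of $P_M\phi$, for some $M$, which
is bounded together with its derivatives. The gradient $DF$ is defined by
$dF[a]=N\<DF,a\>$. For $\eps\ge0$ consider on cylinder functions the form
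\[
\mc E(F,F)=N\,\E_\mu\<DF,-\Delta_LDF\>,
\]
with $\Delta_L=\Delta$ if $\eps=0$. This form is closable in $L^2(\mu)$. For
$\eps>0$ this is classical, and for $\eps=0$ we prove it in Section \ref{ibp}. The
\emph{conservative dynamics} is the symmetric Markov semigroup of its closure. For
$\eps>0$ it is the diffusion
\[
d\phi=\Delta_L\big(-\Delta^\eps\phi+\lambda\phi^3+(r+c_\eps)\phi\big)dt
+\sqrt{-2\Delta_L}\,d\beta ,
\]
where $\beta$ is a Brownian motion with $\E(\int a\beta_t)^2=t\int a^2$. This is
the lattice version of \eqref{spde}, with time already accelerated by $L^2$. For
$\eps=0$ and $d=2$, the Dirichlet form construction is identified with the
pathwise solution of \eqref{spde} in \cite{RYZ}, on fields of mean zero. For $d=3$
we neither use nor construct a pathwise solution.

We write $\nu_t$ for the law at time $t$ of the dynamics started from
$\nu\ll\mu$.

\subsection{The $H_{-1}$-norm method: heuristics}

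For $\nu=F\mu$ with $\sqrt F$ in the domain of $\mc E$, put
\[
w^\circ=(D\log F)^\circ,\qquad
I(\nu)=\E_\nu\<w^\circ,-\Delta_Lw^\circ\>=4N^{-1}\mc E(\sqrt F,\sqrt F).
\]
If the initial density is bounded above and away from zero, the chain rule gives,
for cylinder functions $\Phi$,
\begin{equation}\label{evol}
\frac d{dt}\E_{\nu_t}\Phi=\E_{\nu_t}\,d\Phi[\Delta_Lw_t^\circ],\qquad
\frac d{dt}H(\nu_t|\mu)=-N I(\nu_t).
\end{equation}
So the law evolves as if $\partial_t\phi=\Delta w^\circ$, and the entropy
production bounds $w^\circ$ in $H^1$. No renormalized power of $\phi$ appears in
\eqref{evol}. If we can replace $w^\circ$ by $f'$ of the macroscopic profile, then
the computation \eqref{mono} applies with $\phi$ in place of $U'$. This leads to
our main result.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, $\lambda>0$ and $r\in\bb R$. Let $L_n\to\infty$ and
$\eps_n\to0$, the value $\eps_n=0$ being allowed. Let $\nu^n$ be probability
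measures such that
\begin{itemize}
\item[i)] $H(\nu^n|\mu^{\eps_n,L_n})\le KL_n^d$ for some constant $K$;
\item[ii)] under $\nu^n$, $\phi$ converges in probability in $H^{-2}(\bb T^d)$ to
some $u_0\in L^2(\bb T^d)$.
\end{itemize}
Let $U$ be the solution of \eqref{pde}. Then for all $T,\delta>0$,
\[
\lim_{n\to\infty}\ \sup_{t\le T}\
\nu^n_t\big(\|\phi-U_t\|_{H^{-2}}>\delta\big)=0 .
\]
\end{theorem}

Every bounded profile $u_0$ arises from such a sequence, even if it takes values
in $[-m^*,m^*]$; see Remark \ref{init}. From now on constants may depend on $K$.

\subsection{The $H_{-1}$-norm method: proof of the theorem}

We need two static lemmas. The second is the one-block estimate.

\begin{lemma}\label{l1}
Let $\eps\ge0$ and $H(\nu|\mu)\le KN$. Then $\E_\nu\|\phi\|^2_{H^{-7/4}}\le C$,
and $\E_\nu\|P_M\phi\|^2\le C(1+M^d/N)$ for $M\ge1$.
\end{lemma}

\begin{lemma}\label{l2}
Let $\eps_n,L_n$ be as in Theorem \ref{main}. Suppose that
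$H(\nu^n|\mu^{\eps_n,L_n})\le KL_n^d$ and $\sup_nI(\nu^n)<\infty$. If
$(\phi,w^\circ)$ converges in law in $H^{-2}\times L^2$ to $(u,\omega)$, then
almost surely $f'(u)\in L^2$ and
\[
\E[\omega\,|\,u]=f'(u)^\circ .
\]
\end{lemma}

Under the two bounds assumed in Lemma \ref{l2}, the pair $(\phi,w^\circ)$ is
tight. Any limit point satisfies
\begin{equation}\label{lim}
\E\|u\|^2\le C,\qquad
\E\|\nabla f'(u)\|^2\le\E\|\nabla\omega\|^2\le\limsup_nI(\nu^n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Changing $\nu^n$ by $1/n$ in total variation, and $K$ to $K+1$, we may assume that
its density is bounded above and away from zero. By \eqref{evol},
$H(\nu^n_t|\mu)\le KN$ and $\int_0^TI(\nu_t^n)dt\le K$, and the law of $\bar\phi$
does not depend on $t$.

Let $U'$ solve \eqref{pde} with a bounded datum $u_0'$ of mean $\bar u_0$. Put
$R_n(t)=1+I(\nu^n_t)+\|\nabla f'(U'_t)\|^2$, so that
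$\sup_n\int_0^TR_n<\infty$. With $\theta(x)=x/(1+x)$, define
\[
e_n(t)=\E_{\nu_t^n}\,\theta\big(\|P_M(\phi-U'_t)\|_{-1}^2\big).
\]
By \eqref{evol}, $e_n$ is absolutely continuous and
\[
\dot e_n(t)=2\,\E_{\nu_t^n}\Big[\theta'(\cdots)\,
\big\<(-\Delta)^{-1}P_M(\phi-U_t')^\circ,\
\Delta_Lw_t^\circ-\Delta f'(U'_t)\big\>\Big].
\]
Since $x\theta'(x^2)$ is bounded, $|\dot e_n|\le CR_n^{1/2}$. We claim that for
some $C_1$ independent of $M$, and a.e.\ $t$,
\begin{equation}\label{claim}
\limsup_n\big\{\dot e_n(t)_+-C_1R_n(t)/M\big\}\le0 .
\end{equation}
This is clear along subsequences on which $R_n(t)\to\infty$. Otherwise we may
assume that $R_n(t)\to R<\infty$ and that $(\phi,w^\circ_t)$ converges in law to
some $(u,\omega)$. Then $\bar u=\bar u_0$. The integrand in $\dot e_n$ is bounded
in $L^2$, so Lemma \ref{l2} gives
\[
\lim_n\dot e_n(t)=-2\,\E\Big[\theta'(\cdots)\,
\big\<P_M(u-U'_t),f'(u)-f'(U_t')\big\>\Big].
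\]
Without $P_M$ the inner product would be non-negative. Hence, by \eqref{lim}, the
limit is at most
\[
2\,\E\big[\|u-U_t'\|\,\|(1-P_M)(f'(u)-f'(U_t'))\|\big]\le C_1R^{1/2}/M .
\]
This proves \eqref{claim}.

The expression in braces in \eqref{claim} is bounded above by a constant depending
on $M$. Fatou's lemma gives $\limsup_n\int_0^T(\dot e_n)_+\le C/M$, where $C$
depends on $u_0'$ and $T$ but not on $M$. Since $e_n$ increases with $M$, letting
$M\to\infty$ shows that for every fixed $M$,
\[
\limsup_n\ \sup_{t\le T}e_n(t)\le\|u_0-u_0'\|_{-1}^2 .
\]
Now let $u_0'\to u_0$ and use Proposition \ref{wp}. We find that
$P_M(\phi-U_t)\to0$ in probability, uniformly in $t\le T$. The high frequencies
are controlled by Lemma \ref{l1}.
\end{proof}

\section{The one-block estimate}\label{s5}

Call a density \emph{regular} if it is a cylinder function bounded away from zero.
It is enough to prove Lemmas \ref{l1} and \ref{l2} for regular densities and
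$\eps>0$. Indeed, fix $(\eps,L)$. By truncation and density of cylinder functions,
$\sqrt F$ is a limit of square roots of regular densities, with convergence of the
entropies. The limit holds in $L^2(\mu)$, and in the norm of the form if
$I(\nu)<\infty$. The law of $(\phi,w^\circ)$ then converges as well. If $\eps=0$
and $F$ is regular, (f) shows that the normalized measures $F\mu^{\eps',L}$
approximate $F\mu^{0,L}$ in all these respects as $\eps'\to0$.

In this section, therefore, $\eps>0$ and $H(\nu|\mu)\le KN$.

\subsection{The observation process}

Sample $\phi$ from $\nu$, let $\beta$ be an independent Brownian motion as above,
and put
\[
g_\sigma=\sigma\phi+\beta_\sigma,\qquad y_\sigma=g_\sigma/\sigma,\qquad
a_\sigma=\E[\phi\,|\,g_\sigma],\qquad z_\sigma=\int_0^\sigma a_t\,dt .
\]
We recall some standard facts of filtering theory; see \cite{EM}. Given
$(g_t)_{t\le\sigma}$, the law of $\phi$ is proportional to
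$F\mu_{\sigma,g_\sigma}$. The innovation $B_\sigma=g_\sigma-z_\sigma$ is a
Brownian motion in the filtration of $g$. For deterministic $k$, It\^o's formula
gives
\begin{equation}\label{filter}
da_\sigma=\Cov(\phi|g_\sigma)\,dB_\sigma,\qquad
d\big[b_\sigma(g_\sigma+k)\big]
=\Sigma_\sigma(g_\sigma+k)\big(dg_\sigma-b_\sigma(g_\sigma+k)\,d\sigma\big).
\end{equation}
By Girsanov's formula and contraction of relative entropy, for $t\ge0$,
\begin{equation}\label{girs}
\frac N2\int_0^\infty\E\|a_\sigma-b_{t+\sigma}(g_\sigma)\|^2d\sigma
\le H(\nu|\mu_{t,0}).
\end{equation}

\begin{lemma}\label{drift}
For $\sigma\ge s$, both $\E\|z_\sigma/\sigma\|^2$ and
$\E\|b_\sigma(g_\sigma)\|^2$ are at most $C\rho_\sigma^2\log^2\sigma$.
\end{lemma}

\begin{proof}
By (a), the odd map $b_{s+t}$ is $\chi_{s+t}$-Lipschitz for $\|\cdot\|$. By (a)
and the Gaussian Poincar\'e inequality,
$\E\|b_{s+t}(B_t)\|^2\le t|S_{s+t}|_2^2\le C\rho_{s+t}^2$. Let
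$j(t)^2=\E\|a_t-b_{s+t}(g_t)\|^2$. Then $\int_0^\infty j^2\le C$, by \eqref{girs}
and Proposition \ref{press}. The function $x(t)=(\E\|z_t\|^2)^{1/2}$ satisfies
\[
x(\sigma)\le\int_0^\sigma\big(\chi_{s+t}\,x(t)+C\rho_{s+t}+j(t)\big)dt .
\]
Gronwall's lemma and \eqref{chi} give
\[
x(\sigma)\le C\sigma\int_0^\sigma\frac{\rho_{s+t}+j(t)}{s+t}\,dt
\le C\sigma\rho_\sigma\log\sigma .
\]
The second bound follows by comparing $b_\sigma(g_\sigma)$ with
$b_\sigma(B_\sigma)$ in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l1}]
We have $s\phi=z_s+B_s-\beta_s$ with $\E\|z_s\|^2\le C$. Each Fourier coefficient
of $B_s$ and of $\beta_s$ has variance $s/N$, and $7/4>d/2$.
\end{proof}

The same decomposition gives $\E\<a,\phi\>^2\le C\|a\|^2$. For $\nu=\mu$, which is
translation invariant, it bounds the variance of the integral of $\phi$ over any
fixed cube. Since $S_0\ge0$, it follows that
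\begin{equation}\label{local}
\int_{|x|_\infty\le\ell}S_0(x)\,dx\le C(\ell).
\end{equation}

\subsection{The conditional covariance at small scales}

By (a), $\Sigma_\sigma\le S_\sigma$ in every external field. The next lemma shows
that this is nearly an equality along the observation process.

\begin{lemma}\label{uv}
For $\sigma\ge s$ and deterministic $k$, with $C$ depending also on a bound for
$\|k\|$,
\[
\E\big\|\big(S_\sigma-\Sigma_\sigma(g_\sigma+k)\big)1\big\|^2
\le C\sigma^{-2-1/35}.
\]
\end{lemma}

\begin{proof}
We drop the index $\sigma$. Since $0\le(S-\Sigma)1\le\chi$ pointwise, it suffices
to show that
\begin{equation}\label{uv1}
\E\<1,(S-\Sigma(g+k))1\>\le C\sigma^{-1-1/35}.
\end{equation}

Suppose first that $\sigma>\eps^{-2}$. The Cram\'er--Rao inequality for
translations by constants, together with $c_\eps\le C$ and (a), gives
\[
\<1,\Sigma(g+k)1\>\ge\big(\sigma+C+3\lambda S(0)+3\lambda\|b(g+k)\|^2\big)^{-1}.
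\]
Here $S(0)\le\eps^{-d}\chi\le C\rho^2$. By Lemma \ref{drift} and \eqref{chi}, the
left side of \eqref{uv1} is at most $C\sigma^{-3/2}\log^2\sigma$.

Now let $\sigma\le\eps^{-2}$. The function
$\mc D(\gamma)=\<1,\chi\gamma-b(\gamma)\>$ is odd, and (a) gives
\begin{equation}\label{defect}
\mc D(\gamma)-\mc D(\gamma')\le\chi\<1,(\gamma-\gamma')_+\>.
\end{equation}
We compare $g$ with the observation process of a strongly magnetized equilibrium
state. Let $m=\rho\sigma^{1/8}$ and take $\kappa\in[0,Cm^3]$ with
$p'_{\eps,L}(\kappa)=m$. Let $g^+$, $a^+$, $z^+$ be the processes associated with
$\mu_{0,\kappa}$. Then $a_t^+=b_t(g_t^++\kappa)$ is a martingale of mean $m$, so
\[
\E\,\mc D(g^++\kappa)=\chi(\kappa+\sigma m)-m\le C\rho\sigma^{-1/8}.
\]
By (a), both functions $\gamma\mapsto(S\gamma)(x)\pm b(\gamma+\kappa)(x)$ are
increasing. By the FKG inequality their covariance at $\gamma=g^+$ is
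non-negative. Using this, then (a), then Lemma \ref{drift} for $\mu$, we obtain
\[
\Var a^+_\sigma(x)\le\Var(Sg^+)(x)\le\E_\mu\|Sg\|^2\le C\rho^2\log^2\sigma .
\]
The variance of a martingale increases in time, so
$\E\|z^+-\sigma m\|^2\le C\sigma^2\rho^2\log^2\sigma$.

Couple $g=B+z$ and $g^+=B+z^+$ so that their innovations at time $\sigma$ agree.
Use \eqref{defect} and the inequality $(x-\sigma m)_+\le x^2/(\sigma m)$. For
constants $t\in[0,\sigma\rho]$ we get
\[
\E\,\mc D(g+k+t)\le C\rho\sigma^{-1/8}
+\frac{\chi}{\sigma m}\E\|z+k+t-(z^+-\sigma m)\|^2\le C\rho\sigma^{-1/10}.
\]
The same argument applies to $-(g+k+t)$. Hence
$|\E\,\mc D(g+k+t)|\le C\rho\sigma^{-1/10}$.

It remains to pass from increments in $t$ to the derivative at $t=0$. Let
$R=\sigma^{-1/2+1/70}\ge\eps$ and
\[
\delta(t)=\frac1N\,\E\iint_{|x-x'|\le R}\big(S-\Sigma(g+k+t)\big)(x,x')\,dx\,dx'.
\]
Then $0\le\delta(t)\le\frac d{dt}\E\,\mc D(g+k+t)$. Gaussian integration by parts
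in $\beta_\sigma$ gives
\[
\E\int_{|x'-x|\le R}\Sigma(g+k+t)(x,x')\,dx'
=\frac1\sigma\,\E\Big[b(g+k+t)(x)\int_{|x'-x|\le R}\beta_\sigma(x')\,dx'\Big].
\]
Since $b(g+k+t)(x)$ is $\chi$-Lipschitz in $t$, we have
$|\delta'|\le C\sigma^{-3/2}R^{d/2}\le C\rho^{-1}\sigma^{-2+3/140}$. With
$t_0=\rho\sigma^{19/20}$,
\[
\delta(0)\le\frac1{t_0}\int_0^{t_0}\delta(t)\,dt+t_0\sup|\delta'|
\le C\sigma^{-1-1/35}.
\]
Finally, \eqref{SG} and $\int|x|^2G_\sigma\le2d\sigma^{-2}$ give
$\int_{|x|>R}S\le C\sigma^{-1-1/35}$. This proves \eqref{uv1}.
\end{proof}

Let $e$ be a fixed trigonometric polynomial. Pointwise,
$|(S_\sigma-\Sigma_\sigma)e|\le|e|_\infty(S_\sigma-\Sigma_\sigma)1$. Also
$\|(\sigma S_\sigma-1)e\|\le C(e)\sigma^{-1/2}$ by \eqref{SG}. Hence
\begin{equation}\label{uv2}
\E\big\|\big(\sigma\Sigma_\sigma(g_\sigma+k)-1\big)e\big\|^2\le C(e)\sigma^{-1/35}.
\end{equation}
For $t\ge\sigma\ge s$, define $J_{\sigma,t}$ by
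$\partial_tJ_{\sigma,t}=(\Sigma_t(g_t)-t^{-1})J_{\sigma,t}$ and
$J_{\sigma,\sigma}=\mathrm{Id}$. This is the Jacobian of the localization flow;
compare \cite{MS}. By \eqref{chi} its operator norm is at most $C$. We have
\[
J_{\sigma,t}-\mathrm{Id}
=\int_\sigma^tJ_{t',t}\big(\Sigma_{t'}-\tfrac1{t'}\big)dt'
=\int_\sigma^t\big(\Sigma_{t'}-\tfrac1{t'}\big)J_{\sigma,t'}\,dt' .
\]
So \eqref{uv2} gives, uniformly in $t$,
\begin{equation}\label{J}
\E\|J_{\sigma,t}e-e\|^2+\E\|J^*_{\sigma,t}e-e\|^2\le C(e)\sigma^{-1/35}.
\end{equation}

\subsection{Two integration by parts formulas}\label{ibp}

Let $F$ be regular, and let $F_\sigma(y_\sigma)=\E_\mu[F\,|\,y_\sigma]$. Then
\[
w_\sigma:=D\log F_\sigma(y_\sigma)=\sigma\big(a_\sigma-b_\sigma(g_\sigma)\big).
\]
For fixed $\eps$ and $L$, $w_\sigma\to D\log F(\phi)$ in $L^2$ as
$\sigma\to\infty$. Indeed, integration by parts in $\phi$ gives
$w_\sigma=\E_\nu[D\log F-D\mc H\,|\,g_\sigma]+\E_\mu[D\mc H\,|\,g_\sigma]$, and
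the martingale convergence theorem applies.

The first formula involves only the conservative part of the gradient.

\begin{lemma}\label{cons}
Let $\tau'>\tau\ge s$, $J=J_{\tau,\tau'}$ and $\alpha=J^*1$. Let
$\Theta=\Theta(y_\tau)$ be a smooth vector field, bounded with bounded derivative.
Put $A=\bar\alpha\,\Theta-\<\alpha,\Theta\>1$ and
$X=g_\tau-\tau b_\tau(g_\tau)$. Then
\[
\E\<w_{\tau'}^\circ,JA\>=\E\Big[\<X,A\>-\tfrac1N\bar\alpha\dv\Theta
+\tfrac1N\<\alpha,d\Theta[1]\>\Big].
\]
\end{lemma}

\begin{proof}
When $\phi$ has law $\mu$, we have
$dy_t=t^{-1}(b_t(ty_t)-y_t)dt+t^{-1}dB_t$, and the increments of $B$ after time
$\tau$ are independent of $y_\tau$. Condition on these increments. Then
$y_{\tau'}=Y(y_\tau)$ for a smooth map $Y$ with derivative $J$. The function
$m(y)=\<1,Y(y)\>$ has derivative $\<\alpha,\cdot\>$. Since $\<\alpha,A\>=0$, the
vector $JA$ has mean zero. The second derivatives of $m$ cancel in the divergence
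of $A$:
\[
\dv A=\bar\alpha\dv\Theta+d^2m[1,\Theta]-d^2m[\Theta,1]-\<\alpha,d\Theta[1]\>.
\]
The Lebesgue density of $y_\tau$ under $\mu$ has logarithmic derivative
$-N\<X,\cdot\>$. Integrating by parts in $y_\tau$, we find
\begin{equation}\label{lin}
\E_\mu\<(DF_{\tau'})^\circ,JA\>
=\E_\mu\big[F_{\tau'}\,\big(\<X,A\>-N^{-1}\dv A\big)\big].
\end{equation}
This is the claim, because $F_{\tau'}$ is the density of the path
$(g_t)_{t\le\tau'}$ under $\nu$ with respect to its law under $\mu$.
\end{proof}

\begin{proof}[Proof of closability for $\eps=0$]
By linearity, \eqref{lin} holds for every cylinder function $F$. Fix $L$, a
cylinder function $\Phi$ and a trigonometric polynomial $e$ of mean zero. Take
$\Theta=\Phi(y_\tau)e$. By \eqref{J} for $\nu=\mu$, we have
$\E_\mu\|JA-\Phi(\phi)e\|^2\le C\tau^{-1/35}$. By Lemma \ref{drift}, the factor
multiplying $F_{\tau'}$ in \eqref{lin} has $L^2$ norm at most $C(\tau)$. Letting
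$\tau'\to\infty$ gives
\[
\big|\E_\mu[\Phi\<DF,e\>]\big|\le C(\tau)\|F\|_{L^2(\mu)}
+C\tau^{-1/70}\mc E(F,F)^{1/2},
\]
with constants independent of $F$ and $\eps$. By (f) the same holds for $\eps=0$.
Suppose now that $F_j\to0$ in $L^2(\mu)$ and that $(DF_j)^\circ$ converges in
$L^2(\mu;H^1)$. Letting $j\to\infty$ and then $\tau\to\infty$ shows that the limit
is orthogonal to every $\Phi e$. So the limit is zero.
\end{proof}

For the second formula we let the observation of a set $Q\subset\Lambda$ lag
behind. Put $\sigma_t(x)=t$ on $Q$ and $\sigma_t(x)=\max(t,s)$ off $Q$. Let
$\hat g_t(x)=g_{\sigma_t(x)}(x)$, and let $\Pi_t$ be multiplication by
$\partial_t\sigma_t\in\{0,1\}$. For deterministic $k$ write
$\hat b_t=b_{\sigma_t}(\hat g_t+k)$ and
$\hat\Sigma_t=\Sigma_{\sigma_t}(\hat g_t+k)$.

\begin{lemma}\label{transfer}
Let $\tau\ge\max(t_0,s)$. Let $V$ solve $\dot V_t=\Pi_t\hat\Sigma_tV_t$ with
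$V_{t_0}$ deterministic. Let $\zeta=\zeta(y_\tau)$ be smooth and bounded, with
bounded derivative. Then
\[
\E\big[\zeta\<V_{t_0},\phi-\hat b_{t_0}\>\big]
=\E\big[\zeta\<V_\tau,a_\tau-b_\tau(g_\tau+k)\>\big]
+\tau^{-1}\E\<D\zeta,V_\tau-V_{t_0}\>.
\]
\end{lemma}

\begin{proof}
Work in the filtration generated by $\phi$ and by the coordinates $\beta(x)$ up to
the times $\sigma_t(x)$. As in \eqref{filter},
$d\hat b=\hat\Sigma\Pi((\phi-\hat b)dt+d\beta)$. The drift terms cancel, leaving
$d\<V,\phi-\hat b\>=-\<\dot V,d\beta\>$. Integrate in time, multiply by $\zeta$
and take expectations. Gaussian integration by parts for the adapted integrand
$\dot V$ gives the last term. Since $\zeta V_\tau$ is a function of
$(g_t)_{t\le\tau}$, we may replace $\phi$ by $a_\tau$ at time $\tau$.
\end{proof}

\subsection{The pressure in a box}

For an integer $\ell\le L/2$, let $Q_x=x+[0,\ell)^d$. For $\kappa\in\bb R$ and
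$\gamma\in\bb R^\Lambda$ define, with $Q=Q_x$,
\[
q_x(\kappa;\gamma)=\ell^{-d}\log
\frac{Z_{s1_{Q^c}}(\gamma1_{Q^c}+\kappa1_Q)}{Z_{s1_{Q^c}}(\gamma1_{Q^c})}.
\]
This function is convex in $\kappa$. Its derivative $q_x'(\kappa;\gamma)$ is the
mean magnetization in $Q$.

\begin{lemma}\label{box}
Let $\psi,\kappa:\Lambda\to\bb R$ be deterministic, with $|\psi|\le1$, and with
$|\kappa|\le\kappa_0$ where $\psi\ne0$. Put
$\mc Q(\gamma)=N^{-1}\int\psi(x)q_x(\kappa(x);\gamma)\,dx$. Then, with
$C=C(\kappa_0)$,
\begin{gather*}
|\mc Q(\gamma)-\mc Q(\gamma')|\le C\ell^{-1}\|\gamma-\gamma'\|,\qquad
\Var\mc Q(B_s)\le C/N,\\
|\E\mc Q(B_s)-\<\psi,p_{\eps,L}(\kappa)\>|\le C\ell^{-1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $x$ and, by symmetry, a number $\kappa\in[0,\kappa_0]$. The gradient of
$q_x(\kappa;\cdot)$ relative to $\int$ is $\ell^{-d}1_{Q^c}\,j$, where
\[
j=b_{s1_{Q^c}}(\gamma1_{Q^c}+\kappa1_Q)-b_{s1_{Q^c}}(\gamma1_{Q^c}).
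\]
By (a), Griffiths' inequality and Proposition \ref{press},
$0\le j\le2p'_{\eps,L}(\kappa/2)\le C$.

By the FKG inequality, the two measures in the definition of $j$ have a coupling
$\phi\ge\phi'$, and $\E[\phi-\phi']=j$. Observe both fields on $Q$ up to time $s$,
using the same noise. The tower property gives
\[
j=\E\Big[b_s\big(\gamma1_{Q^c}+(\kappa+s\phi+\beta_s)1_Q\big)
-b_s\big(\gamma1_{Q^c}+(s\phi'+\beta_s)1_Q\big)\Big].
\]
Hence $j\le S_s((\kappa+sj)1_Q)\le CS_s1_Q$, by (a). By Proposition \ref{mass},
\[
\ell^{-d}\int_{Q^c}S_s1_Q\le C\ell^{-1}\int|x|S_s(x)\,dx\le C/\ell .
\]
Averaging over $x$ proves the Lipschitz bound. The variance bound then follows
from the Gaussian Poincar\'e inequality.

Let $\tilde q(\kappa)=\E q_x(\kappa;B_s)$, which does not depend on $x$ or $\nu$.
Take $\nu=\mu_{0,\kappa}$. Then $q_x'(\kappa;g_s+\kappa)$ is the conditional mean
of $\ell^{-d}\int_{Q_x}\phi$ given $g_s$ off $Q_x$. Its expectation is therefore
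$p_{\eps,L}'(\kappa)$. Convexity, the Lipschitz bound and Lemma \ref{drift} give
\[
\tilde q(\kappa')-\tilde q(\kappa)\ge(\kappa'-\kappa)\,p'_{\eps,L}(\kappa)-C/\ell,
\qquad|\kappa|,|\kappa'|\le\kappa_0 .
\]
Sum this in both directions along a grid from $0$ to $\kappa$, with mesh at most
$\ell^{-1/2}$ and $O(\ell^{1/2})$ points. Since $p'_{\eps,L}$ is monotone and
bounded there, $|\tilde q(\kappa)-p_{\eps,L}(\kappa)|\le C\ell^{-1/2}$.
\end{proof}

\subsection{Proof of Lemma \ref{l2}}

We omit the index $n$. The symbol $o(1)$ refers to $n\to\infty$ with all other
parameters fixed.

\smallskip
\emph{Step 1: choice of a scale.} Let $v_\sigma=a_\sigma-b_\sigma(g_\sigma)$. Its
derivative in $g_\sigma$ is
$\Gamma_\sigma=\Cov(\phi|g_\sigma)-\Sigma_\sigma(g_\sigma)$. By \eqref{filter},
$dv=-\Sigma v\,d\sigma+\Gamma\,dB$, so
\[
\tfrac d{d\sigma}\E\|v\|^2=-2\E\<v,\Sigma v\>+N^{-1}\E\|\Gamma\|_{\rm HS}^2 .
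\]
By \eqref{girs}, $\int_0^\infty\E\|v_\sigma\|^2d\sigma\le2K$. Hence
$\int_s^\infty\E\|\Gamma_\sigma\|^2_{\rm HS}\,d\sigma\le CN$. For large $n$ choose
$\tau\in[\log L,\log L+1]$ with $\E\|\Gamma_\tau\|^2_{\rm HS}\le CN$. Put
$W=w_\tau$. As a function of $y_\tau$, it has derivative $\tau^2\Gamma_\tau$.

Call a vector field $\Theta$ \emph{admissible} if $(1+\|W\|)\|\Theta\|$ is bounded
uniformly in $n$, and $\Theta$ is a smooth function of $(P_My_\tau,W)$ with $M$
and the Lipschitz constant independent of $n$. Admissible scalars $\zeta$ are
defined in the same way. For these,
\begin{equation}\label{adm}
\E\|d\Theta\|_{\rm HS}^2\le C\tau^4N,\qquad
\E\|D\zeta\|\le C\tau^2N^{-1/2}=o(1).
\end{equation}

\emph{Step 2: for every admissible $\Theta$,}
\begin{equation}\label{key}
\E\<W^\circ,\Theta\>=\E\<w^\circ,\Theta\>+o(1).
\end{equation}
In Lemma \ref{cons} write $X=W+X'$, where $X'=\tau(y_\tau-a_\tau)$. The Lebesgue
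density of $y_\tau$ under $\nu$ has logarithmic derivative $-N\<X',\cdot\>$, and
$dX'=\tau-\tau^2\Cov(\phi|g_\tau)\le\tau$. Put
$\delta(\Theta)=\<X',\Theta\>-N^{-1}\dv\Theta$. Two integrations by parts and
\eqref{adm} give
\[
\E\,\delta(\Theta)^2=N^{-2}\,\E\operatorname{tr}(d\Theta\,d\Theta)
+N^{-1}\E\<\Theta,dX'\,\Theta\>=o(1).
\]
Likewise $\E\,\delta(1)^2=o(1)$. The right side in Lemma \ref{cons} therefore
equals
\[
\E\Big[\<W,A\>+\bar\alpha\,\delta(\Theta)-\<\alpha,\Theta\>\delta(1)
+\tfrac1N\<\alpha,d\Theta[1]\>\Big]=\E\<W,A\>+o(1).
\]
Taking $\tau'=\tau'(n)$ large enough, the left side equals
$\E\<J^*w^\circ,A\>+o(1)$.

We have $\|A-\Theta^\circ\|\le2\|\alpha-1\|\,\|\Theta\|$, and
$\E\|\alpha-1\|^2=o(1)$ by \eqref{J}. The bound on $I(\nu)$ gives
$\E\|(1-P_{M})w^\circ\|^2\le C/M^2$ for every $M$. Together with \eqref{J} this
shows that $\E\|J^*w^\circ-w^\circ\|=o(1)$. Now \eqref{key} follows.

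\smallskip
\emph{Step 3: $W$ is tight in $L^2(\bb T^d)$.} For $R\ge1$, take
$\Theta=W^\circ/(R^2+\|W\|^2)$ in \eqref{key}. This gives
\[
\E\frac{\|W^\circ\|^2}{R^2+\|W\|^2}\le\frac CR+o(1).
\]
For the mean of $W$, fix $\sigma\ge s$. Apply Lemma \ref{transfer} with $k=0$,
$t_0=\sigma$, $V_\sigma=\sigma1$ and $\zeta=\overline W/(R^2+\|W\|^2)$. Then
$V_\tau=\tau J_{\sigma,\tau}1$. By Lemma \ref{drift} and \eqref{adm},
\[
\E\big[\zeta\<J_{\sigma,\tau}1,W\>\big]
=\sigma\,\E\big[\zeta\<1,\phi-b_\sigma(g_\sigma)\>\big]+o(1)\le C(\sigma)/R+o(1).
\]
Replace $J_{\sigma,\tau}1$ by $1$ using \eqref{J}, and add the two estimates:
\[
\limsup_n\E\frac{\|W\|^2}{R^2+\|W\|^2}\le\frac{C(\sigma)}R+C\sigma^{-1/70}.
\]
Letting $R\to\infty$ and then $\sigma\to\infty$ shows that $\|W\|$ is tight.
Finally, take $\Theta=(1-P_M)W/(1+\|W\|^2)$ in \eqref{key}. This gives
\[
\limsup_n\E\frac{\|(1-P_M)W\|^2}{1+\|W\|^2}\le\frac CM ,
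\]
so $W$ is tight.

Pass to a subsequence along which $(\phi,w^\circ,W,\|z_s\|)$ converges in law to
some $(u,\omega,h,\eta)$. Note that $P_M(y_\tau-\phi)\to0$ in probability. In the
rest of the proof we take
\[
\zeta=\Phi(P_My_\tau,P_MW)/(1+\|W\|^2),
\]
where $\Phi\ge0$ is smooth and bounded, with bounded derivative. The limits of
such functions determine conditional expectations given $(u,h)$. Using
$\Theta=\zeta e$ in \eqref{key}, with $e$ a trigonometric polynomial, we get
\begin{equation}\label{cond}
\E[\omega\,|\,u,h]=h^\circ .
\end{equation}

\emph{Step 4: $h=f'(u)$.} Fix $\kappa\in\bb R$ and
$\psi\in C_c^\infty(\bb T^d\times\bb R)$ with values in $[0,1]$. For $k\in L^2$
put $\psi_k(x)=\psi(x,k(x))$ and
\[
\Xi(u,k)=\big\<\psi_k,\ p(\kappa)-p(k)-(\kappa-k)u\big\>.
\]
Let $k$ be a trigonometric polynomial, and put $c=\psi_k\cdot(\kappa-k)$. The
function $c$ is bounded independently of $k$. Below, the constants $C$ and
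$C(\ell)$ depend on $\psi$ and $\kappa$, but not on $k$ or $\zeta$.

For each $x\in\Lambda$ apply Lemma \ref{transfer} with $Q=Q_x$, $t_0=0$ and
$V_0^x=1_{Q_x}$. Up to time $s$ the solution is non-negative and supported in
$Q_x$, and $\hat\Sigma_t\le S_0$ pointwise. So \eqref{local} gives
$V^x_s\le C(\ell)1_{Q_x}$. After time $s$, (a) gives
\[
0\le V_\tau^x\le C(\ell)\exp\Big(\int_s^\tau S_t\,dt\Big)1_{Q_x}.
\]
By \eqref{chi}, the vector $\ell^{-d}\int c(x)V^x_\tau\,dx$ is therefore bounded
pointwise by $C(\ell)\tau$. Moreover,
\[
\tau\big(a_\tau-b_\tau(g_\tau+k)\big)
=W-k-\int_0^1\big(\tau\Sigma_\tau(g_\tau+tk)-1\big)k\,dt ,
\]
and the last term tends to zero by \eqref{uv2}. Multiply the identities of Lemma
\ref{transfer} by $\ell^{-d}c(x)$ and integrate in $x$. We obtain
\[
\E\Big[\frac\zeta N\int c(x)\,\ell^{-d}\!\int_{Q_x}(\phi-\hat b_0^x)\,dx\Big]
\le C(\ell)\,\E\big[\zeta\|W-k\|\big]+o(1).
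\]

The functions $c$ and $k$ vary by $o(1)$ over a cube $Q_x$. So the term containing
$\phi$ is $\E[\zeta\<c,\phi\>]+o(1)$. By (a) and \eqref{local}, uniformly in $x$
and $g_s$,
\[
\ell^{-d}\int_{Q_x}\hat b_0^x=q_x'(k(x);g_s+k)+o(1).
\]
Convexity gives
\[
c(x)\,q_x'(k(x);\cdot)\le\psi_k(x)\big(q_x(\kappa;\cdot)-q_x(k(x);\cdot)\big).
\]
Apply Lemma \ref{box} to both terms on the right, writing
$g_s+k=B_s+(z_s+k)$, and let $n\to\infty$. Since $\Phi\ge0$ is arbitrary, we find
that almost surely
\[
\Xi(u,k)\ge-C(\ell)\|h-k\|-C\ell^{-1/2}\big(1+\|k\|+\E[\eta\,|\,u,h]\big).
\]

This holds simultaneously for all $\ell$ and all $k$ in a countable dense subset
of $L^2$. The map $k\mapsto\Xi(u,k)$ is continuous on $L^2$. Let first $k\to h$
and then $\ell\to\infty$. We get $\Xi(u,h)\ge0$. Now let $\psi$ and $\kappa$ run
through countable dense sets. Almost surely, for a.e.\ $x$ and all $\kappa$,
\[
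p(\kappa)\ge p(h(x))+(\kappa-h(x))\,u(x).
\]
That is, $u(x)\in\partial p(h(x))$, or equivalently $h=f'(u)$. Together with
\eqref{cond}, this proves Lemma \ref{l2}. \qed

\begin{remark}\label{init}
Let $k\ne0$ be a trigonometric polynomial and $\nu^n=\mu_{0,k}$. Its entropy is at
most $CN(1+\|k\|^2)$, and $a_\tau=b_\tau(g_\tau+k)$. So Step 4, with
$\zeta=\Phi(P_My_\tau)$, gives $\Xi(u,k)\ge0$ directly. Hence $\phi\to p'(k)$ in
probability. Any bounded $u_0$ is a weak limit of uniformly bounded step functions
with values outside $[-m^*,m^*]$. It is therefore a weak limit of functions
$p'(k_j)$ with $k_j$ uniformly bounded trigonometric polynomials. A diagonal
argument gives measures that satisfy the hypotheses of Theorem \ref{main} with
profile $u_0$. The case $\eps_n=0$ follows from (f).
\end{remark}

\appendix
\section{The pressure in large volume}

We complete the proof of Proposition \ref{press}. The monotonicity in the volume
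used below is a classical consequence of the transfer operator representation; see
\cite{Si}.

Fix $\eps>0$ and constants $\sigma,\kappa$. For a rectangular torus of volume
$\mc V$, let $\pi=\mc V^{-1}\log Z_\sigma(\kappa)$. The transfer operator in each
direction is positive and of trace class. As a function of the $i$-th side $t$,
therefore,
\[
\pi=\mathrm{const}+\vartheta_i(t)/\mc V,\qquad
\vartheta_i(t)=\log\Big(1+\sum_jx_j^t\Big),\quad x_j\in[0,1].
\]
So $\pi$ is non-increasing in each side. Let $\pi_\ell$ be its value for the cube
of side $\ell$. Put $\pi_\infty=\inf_\ell\pi_\ell$ and
$\eta(\ell)=\ell^d(\pi_\ell-\pi_\infty)$. Since
$0\le-\Delta^\eps\le4d\eps^{-2}$, we have
\begin{equation}\label{site}
\pi_\infty(\sigma)\ge\pi_\eps(\sigma+4d\eps^{-2})>-\infty .
\end{equation}

Let $L\ge\ell$. Doubling the sides one at a time gives
$\pi_L-\pi_{2L}\le L^{-d}\sum_i\vartheta_i(L)$, where the other sides equal $L$ or
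$2L$. For those tori, monotonicity gives
$\vartheta_i(\ell)\le(2L/\ell)^{d-1}\eta(\ell)$. Clearly
$\vartheta_i(L)\le\vartheta_i(\ell)$. If $L\ge2\ell$, then also
$\sum_jx_j^L\le(\sum_jx_j^\ell)^2$, and so
$\vartheta_i(L)\le4\vartheta_i(\ell)^{5/4}$. Sum over successive doublings, noting
that $\frac54(d-1)<d$. We obtain, with universal constants,
\begin{equation}\label{cas}
0\le\pi_L-\pi_\infty\le C\eta(1)/L\quad(L\ge1),\qquad
\eta(2\ell)\le C_0\,\eta(\ell)^{5/4}.
\end{equation}

Now take $\kappa=0$. We write $\eta(\ell,\sigma)$, and $S^\ell_\sigma$,
$G^\ell_\sigma$ for the kernels on the cube of side $\ell$. Note that
$\partial_\sigma\pi_\ell=-\frac12S^\ell_\sigma(0)$. We bound $\eta$ along the curve
$\sigma=R\ell^{-2}$, with $R$ large, by induction on dyadic $\ell\ge4\eps$.

On a single site,
$\eps^dS^\eps_\sigma(0)\le(\sigma+r+c_\eps)^{-1}$, and $|c_\eps|\le C/\eps$. So
\eqref{site} gives $\eta(\ell,R\ell^{-2})\le C/R$ for $\ell=4\eps$. For the
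induction step we use the standard bound
$G_\sigma^\infty(x)\le C\sigma^{-2}|x|^{-d-2}$. By periodization,
$0\le G^\ell_\sigma(0)-G^\infty_\sigma(0)\le C\sigma^{-2}\ell^{-d-2}$. Together
with \eqref{SG} this yields, for $L\ge2\ell$ and $\sigma\ge R(2\ell)^{-2}\ge s$,
\[
|S_\sigma^{2\ell}(0)-S^L_\sigma(0)|\le C\sigma^{-2}\ell^{-d-2}+C\sigma^{(d-3)/2}.
\]
Integrate over $\sigma\in[R(2\ell)^{-2},R\ell^{-2}]$, let $L\to\infty$, and use
\eqref{cas}:
\[
\eta\big(2\ell,R(2\ell)^{-2}\big)\le C_0\,\eta(\ell,R\ell^{-2})^{5/4}+C/R+CR\ell .
\]
Choose $\eta_0$ with $C_0\eta_0^{1/4}\le\frac12$, then $R$ large, and then a small
dyadic $\ell_0<1$ with $\sigma_1:=R\ell_0^{-2}\ge s$. The induction gives
$\eta(\ell_0,\sigma_1)\le\eta_0$ whenever $4\eps\le\ell_0$. Hence
$\eta(1,\sigma_1)\le C$. The finitely many remaining meshes only change $C$.

Let $-s\le\sigma\le\sigma_1$. On the unit torus, (d) and (f) give
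$S^1_\sigma(0)\le G_1^\infty(0)+C$. For every $L\ge1$, Griffiths' inequality and
\eqref{SG} give $S_\sigma^L(0)\ge S^L_{\sigma_1}(0)\ge G_1^\infty(0)-C$.
Integrating down from $\sigma_1$, we get $\eta(1,\sigma)\le C$. Therefore
\begin{align*}
\pi_L(s)+\pi_L(-s)-2\pi_L(0)&\le\pi_1(s)+\pi_1(-s)-2\pi_1(0)+C\\
&\le\tfrac s2\big(S^1_{-s}(0)-S^1_s(0)\big)+C\le C .
\end{align*}
This is item i) of Proposition \ref{press}, and item ii) follows as explained
there.

Finally take $\sigma=0$ and any $\kappa$. The function $\pi_\infty$ is even and
convex in $\kappa$, so it is minimal at $\kappa=0$. Hence in the field $\kappa$ we
have $\eta(1)\le C+p_{\eps,1}(\kappa)\le C(1+\kappa^2)$. By \eqref{cas},
\[
|p_{\eps,L}(\kappa)-p_{\eps,L'}(\kappa)|\le C(1+\kappa^2)/L,\qquad L'\ge L .
\]
For fixed $L$, $p_{\eps,L}\to p_{0,L}$ as $\eps\to0$, by (f) and item ii). So the
joint limit $p$ exists. By convexity the convergence is locally uniform.

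\begin{thebibliography}{99}

\bibitem{BD} R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for the
$\varphi^4_2$ and $\varphi^4_3$ measures, \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{Br} H. Br\'ezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de
contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{BFS} D. Brydges, J. Fr\"ohlich and A. Sokal, A new proof of the existence
and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field
theories, \emph{Comm. Math. Phys.} 91 (1983).

\bibitem{CY} C.-C. Chang and H.-T. Yau, Fluctuations of one dimensional
Ginzburg--Landau models in nonequilibrium, \emph{Comm. Math. Phys.} 145 (1992).

\bibitem{DSS} J. Ding, J. Song and R. Sun, A new correlation inequality for Ising
models with external fields, \emph{Probab. Theory Related Fields} 186 (2023).

\bibitem{EM} A. El Alaoui and A. Montanari, An information-theoretic view of
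stochastic localization, \emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a
stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).

\bibitem{Fu} T. Funaki, Derivation of the hydrodynamical equation for
one-dimensional Ginzburg--Landau model, \emph{Probab. Theory Related Fields} 82
(1989).

\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer, Phase transitions for $\phi^4_2$
quantum fields, \emph{Comm. Math. Phys.} 45 (1975).

\bibitem{GQ} J. Gravner and J. Quastel, Internal DLA and the Stefan problem,
\emph{Ann. Probab.} 28 (2000).

\bibitem{GH} M. Gubinelli and M. Hofmanov\'a, A PDE construction of the Euclidean
$\Phi^4_3$ quantum field theory, \emph{Comm. Math. Phys.} 384 (2021).

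\bibitem{GRS} F. Guerra, L. Rosen and B. Simon, Boundary conditions for the
$P(\phi)_2$ Euclidean field theory, \emph{Ann. Inst. H. Poincar\'e A} 25 (1976).

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear
diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math.
Phys.} 118 (1988).

\bibitem{HM} M. Hairer and K. Matetski, Discretisations of rough stochastic PDEs,
\emph{Ann. Probab.} 46 (2018).

\bibitem{HH} P. C. Hohenberg and B. I. Halperin, Theory of dynamic critical
phenomena, \emph{Rev. Mod. Phys.} 49 (1977).

\bibitem{J} M. Jara, Hydrodynamic limit for a zero-range process in the Sierpinski
gasket, \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{MS} D. Mikulincer and Y. Shenfeld, The Brownian transport map,
arXiv:2111.11521.

\bibitem{N} C. M. Newman, Inequalities for Ising models and field theories which
obey the Lee--Yang theorem, \emph{Comm. Math. Phys.} 41 (1975).

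\bibitem{P} Y. M. Park, Convergence of lattice approximations and infinite volume
limit in the $(\lambda\phi^4-\sigma\phi^2-\mu\phi)_3$ field theory, \emph{J. Math.
Phys.} 18 (1977).

\bibitem{PW} J. Peroni and H. Weber, Ergodicity of the infinite-volume $\Phi^4_3$
dynamics up to the critical temperature, arXiv:2612.37339.

\bibitem{R} F. Rezakhanlou, Hydrodynamic limit for a system with finite range
interactions, \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{RYZ} M. R\"ockner, H. Yang and R. Zhu, Conservative stochastic
two-dimensional Cahn--Hilliard equation, \emph{Ann. Appl. Probab.} 31 (2021).

\bibitem{Si} B. Simon, \emph{The $P(\phi)_2$ Euclidean (quantum) field theory},
Princeton University Press, 1974.

\bibitem{SG} B. Simon and R. B. Griffiths, The $(\phi^4)_2$ field theory as a
classical Ising model, \emph{Comm. Math. Phys.} 33 (1973).

\end{thebibliography}
\end{document}
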